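\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Gm}{G_{\mathsf m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eve}{{\bar 0}}
\newcommand{\odd}{{\bar 1}}
\newcommand{\MF}{\mathsf{MF}}
\newcommand{\mf}{\mathsf{mf}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Lie}{\mathsf{Lie}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Spec}{\mathsf{Spec}}
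\newcommand{\smod}{\text{-}\mathsf{smod}}
\newcommand{\res}{\mathsf{res}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title[Frobenius kernels of supergroups and Slodowy varieties]{Frobenius kernels of classical supergroups and coherent sheaves on Slodowy varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a general linear or ortho-symplectic supergroup in odd characteristic.
We show that the derived category of the first Frobenius kernel of $\G$ is equivalent to that of dg coherent sheaves on a disjoint union of parabolic Slodowy varieties of a larger ordinary group.
More generally, for every nilpotent $p$-character we describe the derived category of the reduced enveloping superalgebra by matrix factorizations on the same varieties.
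This is a super-analogue of the Bezrukavnikov--Mirkovi\'c--Rumynin theorem which includes all atypical blocks and all odd primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $\Bbbk$ be an algebraically closed field of characteristic $p>2$.
The modular representation theory of a reductive group $G$ over $\Bbbk$ rests on two kinds of results.
Steinberg's tensor product theorem reduces simple $G$-modules to simple modules over the first Frobenius kernel $G_1$, that is, to restricted $\Lie(G)$-modules.
The categories of $\Lie(G)$-modules are then described by geometry.
Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR08,BMR06} identified their derived categories with those of coherent sheaves near Springer fibers.
In the Koszul dual form of this result, a block of $G_1$ corresponds to dg sheaves on the cotangent bundle of a partial flag variety \cite{Ric10}; see also \cite{ABG04,AR18}.
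This geometry underlies the proof in \cite{BM13} of Lusztig's conjectures on modular Lie algebras.

For a supergroup $\G$, results of the first kind are available.
Steinberg's theorem was proved for the general linear, queer and ortho-symplectic supergroups in \cite{Kuj06,BK03,SW08}, and Shibata \cite{Shi24} treated split quasireductive supergroups whose root system has a special base.
Wang and Zhao \cite{WZ09} reduced the study of modules over a basic classical Lie superalgebra to nilpotent $p$-characters.
It is natural to ask for a result of the second kind, and to our knowledge none has been published.
There are two difficulties:
\begin{enumerate}
\item localization on flag supervarieties does not give an equivalence at atypical central characters, even in characteristic zero (see \cite{Pim21} for a monadic substitute);
\item the flag variety of the even part is too small.
For $\mathbb{GL}(1|1)$ it is a point, while the principal block of $\G_1$ has $p$ simple supermodules up to parity.
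\end{enumerate}

In this paper we show that the right varieties belong to an ordinary group whose rank grows with $p$.
Let $\G$ be $\mathbb{GL}(m|n)$ or $\mathbb{OS}p(m|n)$, where $n>0$, and $n$ is even in the second case.
Set $\g:=\Lie(\G)$ and
\[
N:=m+(p-1)n,\qquad H:=\mathrm{GL}_N\ \text{ or }\ \mathrm{SO}_N,\qquad \h:=\Lie(H).
\]
Let $e\in\h$ be nilpotent of Jordan type $((p-1)^n,1^m)$, and let $S$ be the transversal slice at $e$ chosen in Section~\ref{sec:slice}.
Let $\Omega$ be the set of dominant weights of $H$ whose coordinates have absolute value at most $(p-1)/2$.
Each $\nu\in\Omega$ defines a parabolic subgroup $P_\nu$ with nilradical $\fu_\nu$, and a \emph{parabolic Slodowy variety}
\[
X_\nu:=\{(gP_\nu,s)\in H/P_\nu\times S \mid s\in \mathsf{Ad}(g)\fu_\nu\}.
\]
It is smooth (possibly empty) and has a natural $\Gm$-action.
An element $\chi\in\g_\eve^*$ defines a function of degree $2$ on $X_\nu$, again denoted by $\chi$.
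We write $\mf(X_\nu,\chi)$ for the category of graded matrix factorizations of this function (Section~\ref{sec:fact}), and $(1)$ as a superscript for Frobenius twists.
Finally, $U_\chi(\g)\smod$ denotes the category of finite-dimensional supermodules over the reduced enveloping superalgebra, with even morphisms, and $\Pi$ is the parity change.

\begin{thm}\label{thm:main}
For every odd prime $p$ and every nilpotent $\chi\in\g_\eve^*$, there is an equivalence of triangulated categories
\[
D^b\big(U_\chi(\g)\smod\big)\;\simeq\;\prod_{\nu\in\Omega}\mf\big(X_\nu^{(1)},\chi^{(1)}\big),
\]
under which $\Pi[1]$ corresponds to the grading twist.
\end{thm}

For $\chi=0$ the left hand side is the derived category of $\G_1$, because $U_0(\g)$ is the super-hyperalgebra of $\G_1$ (see \cite[Section~3.4]{Shi24}).
The right hand side then consists of dg coherent sheaves, a function of degree $j$ being placed in cohomological degree $j$.
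Thus extensions between $\G_1$-supermodules are computed by coherent cohomology, and the blocks of $\G_1$ are the connected components of $\bigsqcup_\nu X_\nu$ (Corollaries~\ref{cor:ext} and~\ref{cor:blocks}).
For $\mathbb{GL}(m|n)$ the $X_\nu$ are the varieties which, over $\mathbb C$, are Nakajima quiver varieties of type $A_{p-1}$ \cite{Maf05}.
For $\mathbb{GL}(1|1)$ the theorem is a form of the McKay correspondence for the singularity $xy=z^p$ (Example~\ref{ex:gl}).

We prove the theorem by comparing both sides with matrix factorizations of one central element of $U(\h)\otimes\cO(S^{(1)})$.
The comparison with geometry uses localization for $\h$, following \cite{BMR06}, and Kn\"orrer periodicity.
The main new step is the comparison with $\g$ (Theorem~\ref{thm:super}): the superalgebra $U_\chi(\g)$ appears as the endomorphism algebra of a factorization induced from a subalgebra $\mathfrak{sp}_{p-1}\subset\h$.

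The idea that a Jordan block of size $p-1$ behaves like an odd line comes from the theory of semisimplification; Kannan \cite{Kan21} used it to construct Lie superalgebras from Lie algebras.
Ostrik and Utiralova \cite[Conjecture~6.5]{OU26} predicted a relation between Slodowy slices and the cohomology of certain tensor categories built from quantum groups, with a heuristic based on semisimplification.
The use of central hypersurfaces goes back to support theory \cite{AB00,NP23}.
We do not treat higher Frobenius kernels, the queer and periplectic series, or the derived category of $\G$ itself.

\subsection*{Organization of this paper}
Section~\ref{sec:prelim} collects facts on factorizations.
In Section~\ref{sec:ambient} we define the slice, the varieties $X_\nu$ and the central element.
Section~\ref{sec:loc} relates its factorizations to the $X_\nu$, and Section~\ref{sec:super} relates them to $\g$-supermodules.
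Theorem~\ref{thm:main} and its consequences are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Factorizations}\label{sec:fact}
The word \emph{graded} means $\mathbb Z$-graded or $\Gm$-equivariant, and $M(j)_i=M_{i+j}$.
Let $A$ be a graded noetherian algebra of finite global dimension, or a graded Azumaya algebra on a smooth quasi-projective $\Gm$-variety.
Let $w$ be a central element of degree $\kappa>0$; the number $\kappa$ is part of the data even if $w=0$.
A \emph{factorization} of $w$ is a diagram $M^0\to M^1\to M^0(\kappa)$ of graded (quasi-coherent) $A$-modules in which both compositions are $w$.
A graded module killed by $w$ is viewed as a factorization with $M^1=0$.

Let $\MF(A,w)$ be the homotopy category of factorizations modulo the thick subcategory generated by totalizations of short exact sequences.
It is triangulated, with $[2]=(\kappa)$.
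We use the following standard facts; see \cite[\S\S3.6, 3.11]{Pos11}, \cite[\S1]{EP15} and \cite[\S2]{BDFIK16}.
Every factorization has a finite resolution by factorizations with injective terms and, if $A$ is a ring, by factorizations with projective terms.
Morphisms into the former, or out of the latter, are computed in the homotopy category.
The category $\MF(A,w)$ has direct sums and is compactly generated by the factorizations with finitely generated (coherent) terms.
Its subcategory of compact objects is denoted by $\mf(A,w)$.
For $A=\cO_X$ we write $\MF(X,w)$ and $\mf(X,w)$.

Short exact sequences give triangles.
Hence a factorization with an exhaustive increasing filtration lies in the localizing subcategory generated by the subquotients.
By \v Cech resolutions, an object is zero if it is zero on each member of a finite cover by invariant affine open sets.

Let $I$ be an ideal generated by homogeneous central elements $z_1,\dots,z_c$.
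A module is \emph{$I$-torsion} if $I$ acts on it locally nilpotently.
We define $\MF_I(A,w)$ as above, using only $I$-torsion modules.

\begin{lemm}\label{lem:supp}
\begin{enumerate}
\item The functor $\MF_I(A,w)\to\MF(A,w)$ is fully faithful.
Its essential image consists of the $M$ with $M[z_i^{-1}]\cong0$ for all $i$.
\item If $A$ is a ring and $z=D(w)$ for a homogeneous derivation $D$ of $A$, then $z$ acts by zero on every object of $\MF(A,w)$.
In particular, $M[z^{-1}]\cong0$ for all $M$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) By the Artin--Rees lemma, injective hulls of $I$-torsion modules are $I$-torsion.
So morphisms in both categories are computed by the same resolutions.
If all $M[z_i^{-1}]$ vanish, then $M$ is isomorphic to the totalization of the complex $M\to\bigoplus_iM[z_i^{-1}]\to\cdots\to M[(z_1\cdots z_c)^{-1}]$, whose cohomology factorizations are $I$-torsion.
The converse is clear.

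(2) We may assume that $M$ has projective terms.
These admit homogeneous $\Bbbk$-linear operators $\nabla$ with $\nabla(am)=D(a)m+a\nabla(m)$.
The commutator of $\nabla$ with the differential is $A$-linear and is a null-homotopy of $D(w)$.
\end{proof}

\subsection{Kn\"orrer periodicity}
Let $A$ be a ring as above, and let $w=w_0+\sum_{i=1}^ct_iz_i\in A[t_1,\dots,t_c]$ be homogeneous, with $w_0$ and the $z_i$ central in $A$.
Letting the $t_i$ act by zero defines a functor $j_*:\MF(A,w_0)\to\MF(A[t],w)$.

\begin{lemm}\label{lem:koszul}
Let $M,M'$ be factorizations of $w_0$, and suppose that $z=(z_1,\dots,z_c)$ is a regular sequence on the terms of $M'$.
Then
\[
\Hom(j_*M,j_*M')\cong\Hom(M,M'/zM').
\]
For $\phi:M\to M'$, this isomorphism sends $j_*\phi$ to $\phi$ followed by the projection.
\end{lemm}
\begin{proof}
We may assume that $M$ has projective terms.
Let $\widetilde M:=M\otimes\Bbbk[t]\otimes\bigwedge(\theta_1,\dots,\theta_c)$, with differential $d_M+\sum_i(t_i\partial_{\theta_i}+z_i\theta_i)$.
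This is a factorization of $w$ with projective terms.
Setting $t_i=\theta_i=0$ for one $i$ at a time gives surjections whose kernels are contracted by $t_i^{-1}\theta_i$.
Hence $\widetilde M\cong j_*M$.
The complex of homomorphisms from $\widetilde M$ to $j_*M'$ is the complex of homomorphisms from $M$ to the totalized Koszul complex of $z$ on $M'$.
That Koszul complex is a finite resolution of $M'/zM'$.
\end{proof}

The next result is a version of Kn\"orrer periodicity \cite{Kno87,Orl06,Isi13,Shp12,Hir17}.
We give a proof since we need the graded statement in positive characteristic.

\begin{prop}\label{prp:knorrer}
Let $q:E\to B$ be a graded vector bundle over a smooth quasi-projective $\Gm$-variety.
Let $w=\sigma+q^*f$ be homogeneous, where $f\in\cO(B)$ and $\sigma$ is fiberwise linear.
Suppose that $\sigma$, as a section of $E^*$, is transversal to the zero section, and let $X$ be its zero locus.
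Then $\MF(X,f|_X)\simeq\MF(E,w)$.
\end{prop}
\begin{proof}
Let $i:E|_X\hookrightarrow E$, and consider the exact functor $i_*q^*$.
It has a right adjoint $q_*i^!$, and both commute with restriction to invariant open subsets of $B$.
So we may assume that $B$ is affine and that $E$ has homogeneous fiber coordinates $y_1,\dots,y_c$.
Then $w=f+\sum y_i\sigma_i$.

As $\sigma_i=\partial w/\partial y_i$, Lemma~\ref{lem:supp} shows that $\MF(E,w)$ depends only on the infinitesimal neighborhoods of $E|_X$.
Since $X$ is smooth and affine, there are compatible graded isomorphisms $\cO(B)/(\sigma_1,\dots,\sigma_c)^r\cong\cO(X)[\sigma_1,\dots,\sigma_c]/(\sigma_1,\dots,\sigma_c)^r$.
Write $f=f|_X+\sum\sigma_if_i$ in the graded completion, and replace $y_i$ by $y_i+f_i$.
This reduces us to Lemma~\ref{lem:koszul} with $A=\cO(X)[y]$, $w_0=f|_X$, $t_i=\sigma_i$ and $z_i=y_i$.
That lemma gives
\[
\Hom(j_*M[y],j_*M'[y])\cong\Hom_A(M[y],M')\cong\Hom_{\cO(X)}(M,M'),
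\]
so our functor is fully faithful.
It preserves direct sums.
By Lemma~\ref{lem:supp}, the target is generated by the objects $j_*M$.
Each factorization $M$ over $A$ has a finite Koszul resolution by sums of twists of $A\otimes_{\cO(X)}M$.
Hence the functor is essentially surjective.
\end{proof}

\section{The Ambient Lie Algebra}\label{sec:ambient}

\subsection{A Jordan block of size $p-1$}\label{sec:jordan}
Let $J$ have a basis $x_0,\dots,x_{p-2}$ and the symplectic form $(x_i,x_j)=(-1)^i\delta_{i+j,p-2}$.
Set $L:=\mathrm{Sp}(J)$ and $\fl:=\Lie(L)$.
Define $e\in\fl$ by $ex_i=x_{i+1}$, where $x_{p-1}=0$.
Let $\gamma:\Gm\to L$ be the cocharacter for which $x_i$ has degree $2i-(p-2)$.
All $L$-modules are graded by $\gamma$, and $e$ has degree $2$.

A restricted $\fl$-module is called \emph{$e$-free} if it is free over $\Bbbk[e]/(e^p)$.
The tensor product of an $e$-free module with any restricted module is $e$-free.
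Over $\Bbbk[e]/(e^p)$, the module $J$ is the first syzygy of $\Bbbk$, and the second syzygy is $\Bbbk$.
Hence $J\otimes J$ is the sum of $\Bbbk$ and a free module.
As $L$-modules,
\[
J\otimes J=\Bbbk\oplus\Sym^2J\oplus{\textstyle\bigwedge^2_0}J,\qquad \Sym^2J\cong\fl,
\]
where $\bigwedge^2_0J$ is the kernel of the form.
So the last two summands are $e$-free.

Let $\cR$ be the category of finite-dimensional $L$-modules which are direct sums of copies of $\Bbbk$, copies of $J$, and an $e$-free module.
It is closed under tensor products.
The flip acts on $\Bbbk\subset J\otimes J$ by $-1$.
Therefore the quotient of $\cR$ by the morphisms factoring through $e$-free modules is the symmetric monoidal category of finite-dimensional superspaces.
We denote the quotient functor by $M\mapsto\overline M$; thus $\overline J$ is an odd line.

Let $V=V_\eve\oplus V_\odd$ be the natural supermodule of $\G$, and set $\mathbf V:=V_\eve\oplus(V_\odd\otimes J)$.
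In the ortho-symplectic case, $V_\eve$ is orthogonal and $V_\odd$ is symplectic, so $\mathbf V$ is orthogonal.
We realize $H$ as $\mathrm{GL}(\mathbf V)$ or $\mathrm{SO}(\mathbf V)$, and we regard $L$ as a subgroup of $H$.
Since $\overline{\mathbf V}=V$, we have $\overline\h=\g$ as Lie superalgebras.
As a module over $\g_\eve$ and $L$,
\begin{equation}\label{eq:dec}
\h=\g_\eve\oplus(\g_\odd\otimes J)\oplus(\mathfrak a\otimes\Sym^2J)\oplus(\mathfrak a'\otimes{\textstyle\bigwedge^2_0}J)
\end{equation}
for some $\g_\eve$-modules $\mathfrak a,\mathfrak a'$.
Here $\g_\eve=\h^L$ is a restricted subalgebra, and $\fl=1\otimes\Sym^2J$ for an element $1\in\mathfrak a$.

We fix a nilpotent $\chi\in\g_\eve^*$ and extend it by zero on the other summands of \eqref{eq:dec}.
The trace form of $\h$ is non-degenerate, and these summands are orthogonal to $\g_\eve$.
So $\chi=\mathsf{tr}(c\,\cdot\,)$ for a nilpotent element $c\in\g_\eve$.

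\subsection{Slodowy varieties}\label{sec:slice}
In each of the $L$-modules $\Bbbk$, $J$, $\Sym^2J$ and $\bigwedge_0^2J$, choose a graded complement to the image of $e$.
By \eqref{eq:dec} these give a graded $\g_\eve$-stable complement $\fv$ to $[e,\h]$ in $\h$.
All degrees in $\fv$ are non-positive.
For the $e$-free summands this holds because their degrees are at most $2p-4$, while $e^{p-1}$ raises the degree by $2p-2$.

Set $S:=e+\fv$.
The action $a\cdot s:=a^2\mathsf{Ad}(\gamma(a))^{-1}s$ of $\Gm$ contracts $S$ to $e$.
We let $a\in\Gm$ act on flag varieties and on $\h^*$ by $\gamma(a)^{-1}$.
Similarly, we set $\fv_\fl:=\fv\cap\fl$ and $S_\fl:=e+\fv_\fl$.

\emph{Everything in the rest of this section and in Section~\ref{sec:loc} also applies to $(L,S_\fl,0)$ in place of $(H,S,\chi)$.}

\begin{lemm}\label{lem:trans}
For every $s\in S$, the map $\fv\oplus\fv^\perp\to\h$; $(v,x)\mapsto v+[x,s]$ is bijective.
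Moreover, $\chi([x,s])=0$ for all $x\in\fv^\perp$.
\end{lemm}
\begin{proof}
Taking orthogonal complements in $\h=\fv\oplus[e,\h]$ shows that $\fv^\perp$ is a complement to the centralizer of $e$.
This gives bijectivity at $e$, and the contracting action gives it everywhere.
Since $[s,c]=[s-e,c]\in\fv$, we have $\chi([x,s])=\mathsf{tr}(x[s,c])=0$.
\end{proof}

Let $\ft\subset\h$ be the Lie algebra of a maximal torus, with Weyl group $W$.
Lifting the coordinates of a point of $\ft^*(\mathbb F_p)$ to the interval $[-\frac{p-1}2,\frac{p-1}2]$ commutes with $W$.
Hence $\Omega$ is a set of representatives for $\ft^*(\mathbb F_p)/W$, and $\nu\in\Omega$ has the same stabilizer $W_\nu$ as its reduction modulo $p$.
Let $P_\nu$ be the standard parabolic subgroup whose Levi factor $H_\nu$ has Weyl group $W_\nu$.
Then $\nu$ is a character of $P_\nu$.

The variety $X_\nu$ is the zero locus of the section $(gP_\nu,s)\mapsto s\bmod\mathsf{Ad}(g)\fu_\nu$ of a vector bundle on $H/P_\nu\times S$.
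By Lemma~\ref{lem:trans} this section is transversal.
So $X_\nu$ is smooth and projective over $S$, and each of its components has dimension
\begin{equation}\label{eq:dim}
\dim S-\dim H_\nu .
\end{equation}

\subsection{The potential}\label{sec:pot}
Let $U:=U(\h)$, graded by $\gamma$, and let $Z=\cO(\h^{*(1)})$ be its $p$-center.
For $x\in\h$ set $\xi(x):=x^p-x^{[p]}-\chi(x)^p$, and let $\m\subset Z$ be the maximal ideal generated by these elements.
Choose a homogeneous basis $v_1,\dots,v_d$ of $\fv$ extending a basis of $\fv_\fl$.
Let $t_1,\dots,t_d$ be the dual coordinates on $S^{(1)}$.
We set
\[
R:=\cO(S^{(1)})=\Bbbk[t_1,\dots,t_d],\qquad w:=\xi(e)+\sum_{i=1}^dt_i\,\xi(v_i)\in Z\otimes R,
\]
where $\deg t_i=p(2-\deg v_i)>0$.
Thus $w$ has degree $2p$, and it is the Frobenius twist of the function $(\eta,s)\mapsto(\eta-\chi)(s)$ on $\h^*\times S$.
Our main object is
\[
\cT:=\MF(U\otimes R,w),
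\]
together with its subcategory $\cT^c$ of compact objects.

\begin{lemm}\label{lem:crit}
The ideal $\m$ acts by zero on every object of $\cT$.
For $M,M'\in\cT^c$, the $R$-module $\bigoplus_{j\in\mathbb Z}\bigoplus_{i=0,1}\Hom(M,M'(j)[i])$ is finitely generated.
In particular, $\Hom(M,M'[i])=0$ for $i\ll0$.
\end{lemm}
\begin{proof}
For each homogeneous $x\in\h$, there is a homogeneous derivation $D_x$ of $U$ with
\[
D_x(y^p-y^{[p]})=[x,y]^p-[x,y]^{[p]}\quad\text{for all }y\in\h;
\]
see \cite{KR00}.
Indeed, for $x$ in a Chevalley basis, take $-\frac1p\mathsf{ad}(x^p-x^{[p]})$ on the enveloping algebra over $\mathbb Z$.
On the center of $U$ this acts as the divided power $x^{(p)}$ or $\binom xp$, which acts on $\h^{(1)}\subset Z$ as stated.

By Lemma~\ref{lem:trans}, for $x\in\fv^\perp$ the element $D_x(w)$ is $\xi([x,s])$, viewed as a function of $s\in S^{(1)}$.
Also $\partial w/\partial t_i=\xi(v_i)$.
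By the same lemma, every $\xi(y)$ is an $R$-linear combination of these elements.
So the first claim follows from Lemma~\ref{lem:supp}(2).
The module in the second claim is finitely generated over $Z\otimes R$, since $U$ is finite over $Z$, and it is killed by $\m$.
The last claim holds because $R$ is non-negatively graded and $[2]=(2p)$.
\end{proof}

\section{Localization}\label{sec:loc}

\subsection{Singular localization in odd characteristic}
The argument in this subsection is that of \cite{BMR08,BMR06}.
We include it because $p$ is usually smaller than the Coxeter number of $H$, and because we need to keep track of the grading.

Since $p$ is odd, $H$ and its Levi subgroups satisfy Jantzen's standard hypotheses up to a separable isogeny.
We use the following known facts for these groups.
The coordinates on $\ft^*$ are shifted by $\rho$, so that $W$ acts linearly.
\begin{enumerate}
\item[(R1)] We have $C:=U^H\cong\cO(\ft^*)^W$ and $C_0:=Z^H\cong\cO(\ft^{*(1)})^W$, and these are polynomial rings.
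The inclusion $C_0\subset C$ is induced by the Artin--Schreier map $\ft^*\to\ft^{*(1)}$, whose zero fiber is $\ft^*(\mathbb F_p)$.
The center of $U$ is $Z\otimes_{C_0}C$.
See \cite{MR99,BG01}.
\item[(R2)] Over the smooth locus of its center, $U$ is an Azumaya algebra of degree $p^{\dim H/B}$, where $B$ is a Borel subgroup \cite{BG01}.
\item[(R3)] For a parabolic subgroup $P$ with nilradical $\fu$, set $Y_P:=H\times^P(\h/\fu)^*$.
Then $R\Gamma(Y_B,\cO)=\cO(\h^*)\otimes_{\cO(\ft^*)^W}\cO(\ft^*)$.
See \cite[\S3.4]{BMR08}; this follows by graded Nakayama from the corresponding statement for $T^*(H/B)$ in good characteristic \cite[\S\S5.2, 5.3]{BrKu05}.
\end{enumerate}

Fix $\nu\in\Omega$.
Set $\cP:=H/P_\nu$, $Y:=Y_{P_\nu}$ and $C_\nu:=\cO(\ft^*)^{W_\nu}$.
The map $Y_B\to Y$ is, locally on $\cP$, a smooth base change of the corresponding map for $H_\nu$.
So (R3) for $H_\nu$ and $H$, with faithful flatness of $\cO(\ft^*)$ over $C_\nu$, gives
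\begin{equation}\label{eq:gammaY}
R\Gamma(Y,\cO)=\cO(\h^*)\otimes_{\cO(\ft^*)^W}\cO(\ft^*)^{W_\nu}.
\end{equation}

Let $\widetilde\cD$ be the sheaf of invariant crystalline differential operators on the $H_\nu$-torsor $H/R_u(P_\nu)\to\cP$; see \cite[\S1]{BMR06}.
Locally it is $\cD_\cP\otimes U(\Lie(H_\nu))$.
Its associated graded algebra is $\cO_Y$.
Its center is the algebra of functions on $Y^{(1)}\times_{\ft^{*(1)}/W_\nu}\ft^*/W_\nu$.
There is a natural map $U\otimes_CC_\nu\to\Gamma(\widetilde\cD)$.
Passing to associated graded algebras, \eqref{eq:gammaY} shows that $R\Gamma(\widetilde\cD)=U\otimes_CC_\nu$.

As $W_\nu$ is the stabilizer of $\nu$, both maps $\ft^*/W_\nu\to\ft^*/W$ and $\ft^*/W_\nu\to\ft^{*(1)}/W_\nu$ are \'etale at $\nu$.
Choose an affine open neighborhood $\Spec(C')$ of $\nu$ on which they are \'etale, and which contains the image of no other point of $\ft^*(\mathbb F_p)$.
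Set
\[
U':=U\otimes_CC',\qquad \cD:=\widetilde\cD\otimes_{C_\nu}C',\qquad Y':=Y^{(1)}\times_{\ft^{*(1)}/W_\nu}\Spec(C').
\]
Then $R\Gamma(\cD)=U'$, and $U'$ has finite global dimension because $C\to C'$ is \'etale.
The variety $Y'$ is \'etale over $Y^{(1)}$, so it is smooth with trivial canonical bundle.
It is projective over an affine variety.
By (R1) and (R2) for $H_\nu$, and since $\cD_\cP$ is Azumaya, $\cD$ is an Azumaya algebra of degree $p^{\dim H/B}$ on $Y'$.

\begin{lemm}\label{lem:bmr}
The functors $\cD\otimes^L_{U'}-$ and $R\Gamma$ are mutually inverse equivalences between $\MF(U'\otimes R,w)$ and $\MF(\cD\otimes R,w)$.
\end{lemm}
\begin{proof}
First consider the bounded derived category of ungraded coherent $\cD$-modules.
Since $R\Gamma(\cD)=U'$, it has a semiorthogonal decomposition into the thick subcategory generated by $\cD$ and the kernel of $R\Gamma$.
The reduced trace identifies $\cD$ with its dual.
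So by Grothendieck duality, $R\Gamma(\cF)=0$ implies $R\Hom(\cF,\cD)=0$, and the decomposition is a direct product.
Every simple $\cD$-module is supported at a point and has non-zero sections, so it lies in the first factor.
Hence the second factor is zero.
By taking direct limits, $\cD\otimes^L_{U'}R\Gamma(\cF)\to\cF$ is an isomorphism for every quasi-coherent $\cD$-module $\cF$.

Now let $M$ be a factorization with projective terms.
Then $R\Gamma(\cD\otimes_{U'}M)=M$, so the unit of the adjunction is an isomorphism.
Let $\cF$ be a factorization with injective terms, and let $M_\bullet\to\Gamma(\cF)$ be a finite resolution by factorizations with projective terms.
By the first paragraph, $\cD\otimes_{U'}M_\bullet\to\cF$ is again a resolution.
So the counit is an isomorphism.
\end{proof}

\begin{lemm}\label{lem:split}
The category of graded $\m$-torsion $\cD$-modules is equivalent to the category of graded $\m$-torsion quasi-coherent sheaves on $Y^{(1)}$.
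The equivalence is $Z$-linear and commutes with twists.
\end{lemm}
\begin{proof}
Since $\chi$ is nilpotent, the $\m$-torsion $\cD$-modules are the $\m$-torsion $\widetilde\cD$-modules on which $C_\nu$ has generalized character $\nu$.
Tensoring with the $H$-equivariant line bundle on $\cP$ attached to $-\nu$ commutes with $\cO_{Y^{(1)}}$ and changes this character to $0$.

Let $A_r$ be the factor of $U/\m^rU$ on which $C$ has generalized character $0$.
The map $C_0\to C$ is \'etale at $0$.
So by (R1) and (R2), $A_r$ is Azumaya of degree $p^{\dim H/B}$ over $Z/\m^r$.
Its pull-back to $Y^{(1)}$ maps to the factor of $\widetilde\cD/\m^r\widetilde\cD$ at $0$.
The latter is Azumaya of the same degree over $\cO_{Y^{(1)}}/\m^r$, so this map is an isomorphism.

Finally, $A_1$ is a $\mathbb Z$-graded matrix algebra, so it has an idempotent of rank one and degree zero.
Lift it compatibly to idempotents of degree zero in all the $A_r$.
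Multiplication by these idempotents gives the required Morita equivalence.
\end{proof}

\subsection{Factorizations on Slodowy varieties}
Let $\Gm$ act on $X_\nu^{(1)}$ through the Frobenius map.
Then $\chi^{(1)}$ has degree $2p$, and $\boldsymbol\mu_p\subset\Gm$ acts trivially.
Factorizations for this action decompose according to the weights of $\boldsymbol\mu_p$.
Those of weight zero are the factorizations for the action of $\Gm^{(1)}$, in which $\chi^{(1)}$ has degree $2$.
We reserve the notation $\MF(X_\nu^{(1)},\chi^{(1)})$ for the latter.

\begin{thm}\label{thm:geom}
We have $\cT=\prod_{j=0}^{p-1}\cT'(j)$ for a subcategory $\cT'$ which is stable under $(p)$, and
\[
\cT'\simeq\prod_{\nu\in\Omega}\MF(X_\nu^{(1)},\chi^{(1)}).
\]
Here $(p)$ corresponds to the grading twist.
\end{thm}
\begin{proof}
By Lemmas~\ref{lem:supp} and~\ref{lem:crit}, $\cT=\MF_\m(U\otimes R,w)$.
An $\m$-torsion $U$-module is the direct sum of its generalized eigenspaces for $C$, and these are indexed by $\Omega$.
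The modules belonging to $\nu$ are exactly the $\m$-torsion $U'$-modules, by the choice of $C'$.
So $\cT$ is the product over $\nu$ of the categories $\MF_\m(U'\otimes R,w)$.

The equivalence of Lemma~\ref{lem:bmr} commutes with inverting elements of $Z$.
Hence Lemmas~\ref{lem:supp}(1) and~\ref{lem:split} give
\[
\MF_\m(U'\otimes R,w)\simeq\MF_\m(\cD\otimes R,w)\simeq\MF_\m\big((Y\times S)^{(1)},w\big).
\]
The subscript $\m$ can be dropped in the last category.
Indeed, the calculation in Lemma~\ref{lem:crit} applies on each invariant affine open set, with the vector fields of the $H^{(1)}$-action on $Y^{(1)}$ in place of the $D_x$.

Now $Y\times S$ is a vector bundle over $\cP\times S$.
The function $(\eta-\chi)(s)$ is the sum of the fiberwise linear function $\eta(s)$ and the function $-\chi(s)$ on the base.
The former is the transversal section defining $X_\nu$.
By Proposition~\ref{prp:knorrer} we obtain the factorizations of $-\chi^{(1)}$ on $X_\nu^{(1)}$.
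Changing the sign of one differential replaces $-\chi^{(1)}$ by $\chi^{(1)}$.
We let $\cT'$ be the part of $\boldsymbol\mu_p$-weight zero.
\end{proof}

\section{Supermodules as Factorizations}\label{sec:super}

\subsection{The symplectic Lie algebra}
Let $\cT_\fl=\MF(U(\fl)\otimes R_\fl,w_\fl)$ be the category attached to $(L,S_\fl,0)$.
For a graded restricted $\fl$-module $M$, the module $M\otimes R_\fl$ is killed by $w_\fl$.
We denote the resulting object of $\cT_\fl$ by $[M]$.

\begin{prop}\label{prp:base}
\begin{enumerate}
\item The objects $[\Bbbk](j)[i]$ and $[J](j)[i]$ with $0\le j<p$ and $i\in\mathbb Z$ are pairwise orthogonal and have endomorphism ring $\Bbbk$.
Every object of $\cT_\fl$ is a direct sum of copies of them.
\item We have $[J]\cong[\Bbbk](p)[-1]$.
\item If $M$ is finite-dimensional and $e$-free, then $[M]=0$.
\end{enumerate}
In particular, $\Hom([M],[M'])=\Hom(\overline M,\overline{M'})$ for $M,M'\in\cR$.
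\end{prop}
\begin{proof}
Since $\fl$ is $e$-free, $\dim S_\fl=\dim(\fl)/p=(p-1)/2$, which is the rank of $L$.
By \eqref{eq:dim}, the variety $X_\nu$ for $L$ is empty unless $\nu$ is regular.
There is exactly one regular weight in $\Omega$, namely $(\frac{p-1}2,\dots,2,1)$.
For this weight $X_\nu$ is smooth of dimension zero.
Its points are fixed by $\Gm$, so they lie over $e$.
As $e$ preserves a unique complete flag in $J$, the variety $X_\nu$ is one point.

By Theorem~\ref{thm:geom}, $\cT_\fl$ is therefore the category of factorizations of $0$ over $\Bbbk$, with $\kappa=2p$.
So there is an object $E$ such that the $E(j)[i]$ with $0\le j<2p$ and $i\in\mathbb Z$ are pairwise orthogonal with endomorphism ring $\Bbbk$, and every object is a direct sum of copies of them.

Derived restriction to $e\in S_\fl^{(1)}$, followed by restriction to $\Bbbk[e]\subset U(\fl)$, gives a functor
\[
\res:\cT_\fl\longrightarrow\MF(\Bbbk[e],e^p).
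\]
It commutes with sums, shifts and twists.
The target is the stable category of graded $\Bbbk[e]/(e^p)$-modules, and $\res[M]=M$.
Since $\res[\Bbbk]\ne0$, we have $\res(E)\neq0$, so $\res$ kills no non-zero object.
This proves (3).

Both $\res[\Bbbk]$ and $\res[J]$ are indecomposable, so $[\Bbbk]$ and $[J]$ are of the form $E(j)[i]$.
We may take $E=[\Bbbk]$.
The projective cover of $J$ over $\Bbbk[e]/(e^p)$ has its socle in degree $p$.
Hence $J\cong\Bbbk(-p)[1]\cong\Bbbk(p)[-1]$ in the stable category.
The objects $\Bbbk(j)[i]$ with $0\le j<2p$ and $i\in\mathbb Z$ are pairwise non-isomorphic there.
This proves (2), and (1) follows.
\end{proof}

\subsection{Truncated symmetric algebras}
Let $M$ be a finite-dimensional graded restricted $\fl$-module, with a graded complement $\fv_M$ to $eM$.
Set
\[
Q(M):=\Sym(M)/(v^p\mid v\in\fv_M)=\bigoplus_{r\ge0}Q_r(M),
\]
where $r$ is the polynomial degree.
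Since $\fl$ kills $p$-th powers, each $Q_r(M)$ is a graded restricted $\fl$-module.
The next lemma is an infinitesimal form of the periodicity of symmetric powers found by Almkvist and Fossum \cite{AF78}.

\begin{lemm}\label{lem:sym}
If $M$ is $e$-free, then $Q_r(M)$ is $e$-free for all $r\ge1$.
Moreover, $Q_0(J)=\Bbbk$, $Q_1(J)=J$, and $Q_r(J)$ is $e$-free for all $r\geq2$.
\end{lemm}
\begin{proof}
Only the action of $e$ matters, and $Q$ takes direct sums to tensor products.
So let $F$ be free of rank one, with basis $x_i=e^ix_0$ $(0\le i<p)$ and $\fv_F=\Bbbk x_0$.
For $0<i<p$, the module $\bigwedge^iF$ is a summand of $F^{\otimes i}$, so it is free.
Also $\bigwedge^pF=\Bbbk$.
For $r\geq1$, the Koszul complex
\[
0\to\Sym^{r-p}F\otimes{\textstyle\bigwedge^p}F\to\cdots\to\Sym^{r-1}F\otimes F\to\Sym^rF\to0
\]
is exact, and its $p-1$ middle terms are free.
As $p-1$ is even, $\Sym^rF$ and $\Sym^{r-p}F$ are stably isomorphic.
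Thus $\Sym^rF$ is free if $p\nmid r$, and is the sum of $\Bbbk$ and a free module if $p\mid r$.

If $p\mid r$, then $\Bbbk x_0^r$ is a direct summand, with complement the degree $r$ part of the ideal $(x_1,\dots,x_{p-1})$.
This complement is therefore free.
Multiplication by $x_0^p$ is injective and respects these decompositions.
So $Q_r(F)$ is a quotient of a free module by a free submodule for $r\ge1$, and hence it is free.

Finally, $J=F/\Bbbk x_{p-1}$, and $x_{p-1}$ is an invariant non-zero-divisor in $Q(F)$.
The exact sequences $0\to Q_{r-1}(F)\to Q_r(F)\to Q_r(J)\to0$ prove the claim for $J$.
\end{proof}

\subsection{Induced factorizations}
We return to $(H,S,\chi)$.
For $M\in\cT_\fl$, set $\iota M:=U\otimes_{U(\fl)}M$, with $R$ acting through the quotient map $R\to R_\fl$.
This defines an exact functor $\iota:\cT_\fl\to\cT$ which preserves direct sums and compact objects.
Set
\[
K_\eve:=\iota[\Bbbk],\qquad K_\odd:=\iota[J].
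\]
By Proposition~\ref{prp:base}(2), the functor $(p)[-1]$ exchanges these two objects.

\begin{prop}\label{prp:end}
For $0\le j,j'<p$ and $a,b\in\{\eve,\odd\}$, the group $\Hom(K_a(j),K_b(j')[i])$ is zero unless $j=j'$ and $i=0$.
There is a fully faithful functor from free $U_\chi(\g)$-supermodules of finite rank to $\cT$ which sends $U_\chi(\g)$ to $K_\eve$ and $\Pi U_\chi(\g)$ to $K_\odd$.
It intertwines $\Pi$ and $(p)[-1]$.
\end{prop}
\begin{proof}
\emph{Step 1: the functor.}
For $M\in\cT_\fl$ there is a natural morphism
\[
\alpha_M:\iota(\h\otimes M)\longrightarrow\iota M;\qquad u\otimes x\otimes m\longmapsto ux\otimes m,
\]
where $\h$ is the adjoint $\fl$-module.
Its $r$-fold iterate sends $u\otimes x_1\otimes\cdots\otimes x_r\otimes m$ to $ux_1\cdots x_r\otimes m$.
In particular, the second iterate composed with antisymmetrization equals $\alpha_M$ composed with the bracket of $\h$.

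By Proposition~\ref{prp:base}(3), the functor $M\mapsto\iota[M]$ on $\cR$ factors as $M\mapsto I(\overline M)$ for a functor $I$ on superspaces.
The functor $M\mapsto\overline M$ is full and symmetric monoidal, and $\overline\h=\g$.
So $\alpha$ gives natural morphisms $I(\g\otimes E)\to I(E)$ whose iterates satisfy the defining relations of $U(\g)$.
For $x\in\g_\eve$, the element $x^p-x^{[p]}-\chi(x)^p$ of $U(\g)$ induces multiplication by $\xi(x)$.
This is zero by Lemma~\ref{lem:crit}.
We thus obtain natural morphisms $I(U_\chi(\g)\otimes E)\to I(E)$ compatible with the multiplication of $U_\chi(\g)$.

A homomorphism $U_\chi(\g)\otimes E\to U_\chi(\g)\otimes E'$ is an even linear map $f:E\to U_\chi(\g)\otimes E'$.
We send it to $I(f)$ followed by $I(U_\chi(\g)\otimes E')\to I(E')$.
This defines a functor $U_\chi(\g)\otimes E\mapsto I(E)$.
The isomorphism in Proposition~\ref{prp:base}(2) gives $[M\otimes J]\cong[M](p)[-1]$, naturally in $M\in\cR$.
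By naturality of $\alpha$, our functor intertwines $\Pi$ and $(p)[-1]$.

\emph{Step 2: morphisms in $\cT$.}
Choosing a complement to $\Bbbk1$ in $\mathfrak a$, we may write $\h=\fl\oplus\h'$ as $L$-modules, with $\fv=\fv_\fl\oplus\fv'$ and $\fv'\subset\h'$.
We may assume that the $v_i$ outside $\fv_\fl$ form a basis of $\fv'$.
Let $A$ be the quotient of $U$ by the ideal generated by $\xi(\fv')$.

Let $M,M'\in\cR$.
By the PBW theorem, the $\xi(v_i)$ with $v_i\in\fv'$ form a regular sequence on $U\otimes_{U(\fl)}M'$.
Apply Lemma~\ref{lem:koszul} to $U\otimes R_\fl$ and these elements, and then use the adjunction between induction and restriction.
We get
\begin{equation}\label{eq:hom}
\Hom_\cT\big(\iota[M],\iota[M'](j)[i]\big)\cong\Hom_{\cT_\fl}\big([M],[A\otimes_{U(\fl)}M'](j)[i]\big).
\end{equation}
The PBW filtration of $A\otimes_{U(\fl)}M'$ is a filtration by graded restricted $\fl$-modules, with subquotients $Q_r(\h')\otimes M'$.
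By \eqref{eq:dec}, $\h'$ is the sum of $\g_\eve$, of $\dim\g_\odd$ copies of $J$, and of an $e$-free module.
So by Lemma~\ref{lem:sym}, $Q(\h')$ is the direct sum of $e$-free modules and
\[
Q':=\Sym(\g_\eve)/(x^p\mid x\in\g_\eve)\otimes(\Bbbk\oplus J)^{\otimes\dim\g_\odd}\;\in\;\cR.
\]
Since $[M]$ is compact, Proposition~\ref{prp:base} now shows that \eqref{eq:hom} vanishes for $|j|<p$ unless $i=j=0$.
For $i=j=0$ it has a filtration whose $r$-th subquotient is $\Hom(\overline M,\overline{Q'_r}\otimes\overline{M'})$.

\emph{Step 3: comparison.}
By the last assertion of Lemma~\ref{lem:koszul}, the functor of Step~1 followed by \eqref{eq:hom} is induced by the multiplication maps $\h^{\otimes r}\otimes M'\to A\otimes_{U(\fl)}M'$.
Hence it respects the PBW filtration on $\Hom(\overline M,U_\chi(\g)\otimes\overline{M'})$.
Take a PBW monomial $x_1\cdots x_ay_1\cdots y_b$ of $U_\chi(\g)$, with $x_i$ even, $y_i$ odd and $a+b=r$.
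It is represented by the submodule
\[
x_1\otimes\cdots\otimes x_a\otimes(y_1\otimes J)\otimes\cdots\otimes(y_b\otimes J)\subset\h^{\otimes r}.
\]
Multiplication maps the direct sum of these submodules, over all PBW monomials of degree $r$, isomorphically onto $Q'_r$.
So our map is bijective on associated graded spaces, and hence bijective.
\end{proof}

Set $K:=\bigoplus_{j=0}^{p-1}(K_\eve\oplus K_\odd)(j)$, and let $\cL\subset\cT$ be the localizing subcategory generated by $K$.
Let $R_+$ be the ideal $(t_1,\dots,t_d)$.

\begin{lemm}\label{lem:gen}
Every factorization killed by a power of $R_+$ belongs to $\cL$.
\end{lemm}
\begin{proof}
By filtering, we may assume that $R_+M=0$.
Then $M$ is a factorization of $\xi(e)=e^p$ over $U$.
The relative standard resolution of $M$ is finite, is functorial in $M$, and has terms $U\otimes_{U(\fl)}\big(\bigwedge^i(\h/\fl)\otimes M\big)$.
It is exact in every characteristic, since its associated graded complex is a Koszul complex.
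The element $e^p$ is primitive and kills $\bigwedge^i(\h/\fl)$.
So $\bigwedge^i(\h/\fl)\otimes M$ is an object of $\cT_\fl$, and the terms of the resolution lie in the image of $\iota$.
That image is contained in $\cL$ by Proposition~\ref{prp:base}(1).
\end{proof}

\subsection{The equivalence}
A triangulated category is \emph{strongly finitely generated} if there are an object $E$ and an integer $r$ such that every object is obtained from $E$ by shifts, finite sums, summands and at most $r$ cones.
We use the following theorem of Oppermann and \v S\v tov\'i\v cek \cite{OS12}.
If $\Lambda$ is a finite-dimensional algebra, then the only strongly finitely generated thick subcategory of $D^b(\Lambda\text{-}\mathsf{mod})$ containing $\Lambda$ is the whole category.

\begin{thm}\label{thm:super}
We have $\cT^c=\prod_{j=0}^{p-1}\cT''(j)$ for a subcategory $\cT''$ which is stable under $(p)$, and
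\[
\cT''\simeq D^b\big(U_\chi(\g)\smod\big).
\]
Here $(p)$ corresponds to $\Pi[1]$.
\end{thm}
\begin{proof}
Set $\Lambda:=\End(K)^{\mathsf{op}}$.
By Proposition~\ref{prp:end}, $\Lambda\text{-}\mathsf{mod}$ is the product of $p$ copies of $U_\chi(\g)\smod$, and the compact object $K$ has no self-extensions in non-zero degrees.
By Keller's theorem \cite[\S9]{Kel94}, the functor $\Phi:=R\Hom(K,-):\cT\to D(\Lambda)$ restricts to an equivalence on $\cL$, and
\begin{equation}\label{eq:ff}
\Hom(M,M'[i])\longrightarrow\Hom(\Phi M,\Phi M'[i])
\end{equation}
is bijective whenever $M\in\cL$.
We show that $\Phi$ induces an equivalence $\cT^c\simeq D^b(\Lambda\text{-}\mathsf{mod})$.

\emph{Finiteness.}
The element $t_k^2$ has degree $2pd_k$ with $d_k>0$.
So it defines a natural morphism $M\to M[2d_k]$.
This is zero for $M=K$.
By Lemma~\ref{lem:crit}, $\bigoplus_i\Hom(K,M[i])$ is therefore finite-dimensional for every $M\in\cT^c$.
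Thus $\Phi(\cT^c)\subset D^b(\Lambda\text{-}\mathsf{mod})$.

\emph{Full faithfulness.}
Let $M$ be a factorization with finitely generated projective terms, and let $M'\in\cT^c$.
Set $M_k:=M/(t_1^2,\dots,t_k^2)M$.
There are triangles
\[
M_{k-1}[-2d_k]\longrightarrow M_{k-1}\longrightarrow M_k\longrightarrow .
\]
By Lemma~\ref{lem:gen}, \eqref{eq:ff} is bijective for $M_d$ and all $i$.
Suppose that it is bijective for $M_k$ and all $i$.
For $M_{k-1}$, both sides vanish when $i\ll0$, by Lemma~\ref{lem:crit} and the previous paragraph.
By the five lemma, bijectivity for $M_{k-1}$ in degrees $i$ and $i+1$ implies bijectivity in degree $i+2d_k$.
As $2d_k\geq2$, it holds in all degrees.
Descending induction on $k$ gives the claim for $M_0=M$.
Every compact object is a summand of such an $M$.

\emph{Essential surjectivity.}
The image of $\cT^c$ is a thick subcategory containing $\Lambda$.
So it suffices to show that $\cT^c$ is strongly finitely generated.
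Let $M$ be as above.
The generators of $\m$ form a regular sequence on the terms of $M$, and they act by zero on every object of $\cT$.
Hence $M$ is a direct summand of $M/\m M$ in $\cT$.

On $M/\m M$ the differential has square zero.
So $M/\m M$ is an extension of two factorizations with zero differential, whose terms are finitely generated graded modules over $(U/\m U)\otimes R$.
Let $\overline U$ be the quotient of the finite-dimensional algebra $U/\m U$ by its radical, which is a graded ideal.
Each such module has a filtration, of length at most the Loewy length of $U/\m U$, whose subquotients are modules over $\overline U\otimes R$.
This ring has global dimension $d$.
Since $(2p)=[2]$, the object $\bigoplus_{j=0}^{2p-1}(\overline U\otimes R)(j)$ is a strong generator.

Finally, let $\cT''\subset\cT^c$ correspond to the factor of $\Lambda$ with $j=0$.
Since $K_\eve(p)\cong K_\odd[1]$ and $K_\odd(p)\cong K_\eve[1]$, the other factors correspond to the $\cT''(j)$.
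The autoequivalence $(p)[-1]$ of $\cT''$ is a dg functor which acts on free supermodules as $\Pi$, by Proposition~\ref{prp:end}.
So it corresponds to $\Pi$.
\end{proof}

\section{The Main Theorem and Frobenius Kernels}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cT'^c$ be the subcategory of compact objects of $\cT'$.
Theorems~\ref{thm:geom} and~\ref{thm:super} give two product decompositions of $\cT^c$, into the $\cT'^c(j)$ and into the $\cT''(j)$, with $j\in\mathbb Z/p\mathbb Z$.
All factors are closed under direct summands, so their intersections give a common refinement.
Twisting the $j$-th piece by $(-j)$, we obtain
\[
\cT''=\prod_{j}\big(\cT''\cap\cT'^c(j)\big)\simeq\prod_j\big(\cT''(-j)\cap\cT'^c\big)=\cT'^c.
\]
This equivalence commutes with $(p)$, and the theorem follows.
\end{proof}

From now on $\chi=0$, so that $U_\chi(\g)\smod$ is the category of finite-dimensional $\G_1$-supermodules.
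An indecomposable supermodule lies in a single factor of Theorem~\ref{thm:main}.
So this category is a product of abelian subcategories $\cC_\nu$ with $D^b(\cC_\nu)\simeq\mf(X_\nu^{(1)},0)$.
We write $\underline\Ext^k_{\G_1}(M,M'):=\Ext^k(M,M'\oplus\Pi M')$.

\begin{cor}\label{cor:ext}
For each $\nu\in\Omega$, there is a triangulated functor $\Psi$ from the bounded derived category of graded coherent sheaves on $X_\nu^{(1)}$ to $D^b(\cC_\nu)$ with the following properties.
Its image generates $D^b(\cC_\nu)$ as a thick subcategory, $\Psi(\cF(1))\cong\Pi\Psi(\cF)[1]$, and
\[
\underline\Ext^k_{\G_1}(\Psi\cF,\Psi\cF')\cong\bigoplus_{i+j=k}\Ext^i_{X_\nu^{(1)}}(\cF,\cF')_j,
\]
where the subscript $j$ denotes the component of degree $j$.
\end{cor}
\begin{proof}
Let $\Psi$ be totalization followed by the equivalence.
A factorization of $0$ is an extension of two factorizations with zero differential, which proves generation.
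Totalizing a finite injective resolution of $\cF'$ shows that $\Hom(\Psi\cF,\Psi\cF'[k])$ is the sum of the displayed terms with $j$ even.
Replacing $\cF'$ by $\cF'(1)[-1]$ gives the terms with $j$ odd.
\end{proof}

Recall that the \emph{complexity} of a supermodule is the rate of growth of its minimal projective resolution.

\begin{cor}\label{cor:blocks}
The blocks of $\G_1$, up to parity change, correspond bijectively to the connected components of $\bigsqcup_{\nu\in\Omega}X_\nu$.
For a block contained in $\cC_\nu$, the largest complexity of a simple supermodule is $\dim S-\dim H_\nu$.
\end{cor}
\begin{proof}
Let $X$ be a connected component of $X_\nu^{(1)}$.
It gives a non-zero $\Pi$-stable factor of $D^b(\cC_\nu)$.
The degree zero part of $\cO(X)$ is $\Bbbk$.
So by Corollary~\ref{cor:ext}, the image of a graded line bundle on $X$ has a local endomorphism ring.
Any two graded line bundles map non-trivially to twists of a third one, and graded line bundles generate $\mf(X,0)$.
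Hence this factor has no non-trivial $\Pi$-stable decomposition.

Extension groups between objects of $\mf(X,0)$ form finitely generated modules over $\cO(X)$, which is finite over $R$.
So they grow at a rate at most the Krull dimension of $\cO(X)$, and this rate is attained by $\Psi(\cO_X)$.
Since $\Psi(\cO_X)$ is a finite iterated extension of shifts of simple supermodules, the largest complexity equals that Krull dimension.

The map $H\times^{P_\nu}\fu_\nu\to\h$ is generically finite by Richardson's theorem.
By Lemma~\ref{lem:trans}, the action map $H\times X_\nu\to H\times^{P_\nu}\fu_\nu$ is smooth.
So every component of $X_\nu$ meets the open $H$-stable set on which the fibers are finite.
Thus the Krull dimension of $\cO(X)$ is $\dim X$, which is given by \eqref{eq:dim}.
\end{proof}

\begin{ex}\label{ex:gl}
Let $\G=\mathbb{GL}(m|n)$.
A weight $\nu\in\Omega$ is determined by the multiplicities $k_1,\dots,k_p$ of its $p$ possible coordinates, taken in decreasing order.
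The variety $X_\nu$ consists of the pairs $(F_\bullet,s)$, where $s\in S$ and $0=F_0\subset\cdots\subset F_p=\mathbf V$ is a flag with $\dim(F_a/F_{a-1})=k_a$ and $sF_a\subset F_{a-1}$.
We have $\dim S=(m+n)^2+(p-2)n^2$.
So if $X_\nu$ is non-empty, its dimension is
\[
m^2+n^2-\sum_{a=1}^p(k_a-n)^2.
\]

For $m=n=1$, the element $e$ is subregular in $\mathfrak{gl}_p$.
There are $p(p-1)$ weights for which $X_\nu$ is a point.
They account for the typical blocks, which are semisimple.
The only other non-empty $X_\nu$ has all $k_a=1$, and it is the minimal resolution of the surface $xy=z^p$.
It describes the principal block of $\mathbb{GL}(1|1)_1$.
\hfill$\blacksquare$
\end{ex}

\end{document}
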